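\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dn}{\mathrm{d}^{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}

\title[The choice of branch for the quadratic Hessian equation]
{The choice of branch for finite energy solutions\\
of the quadratic Hessian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

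\begin{abstract}
Motivated by the regularity theory of the $\sigma_2$ equation and by the
geometry of hypersurfaces with finite bending energy, we show that in every
dimension a $W^{2,p}$ function solving $\sigma_2(\nabla^2u)=1$ almost
everywhere must be smooth if $p\ge 2$, and need not be if $p<2$. No
admissibility is assumed. We rely on two theorems about square integrable
Codazzi tensors $A$ on a Riemannian manifold: a splitting theorem, by which
$\sgn(\tr A)A$ is again Codazzi whenever $\sigma_2(A)\ge0$, and a separation
theorem, by which $\tr A$ cannot change sign if $\sigma_2(A)$ is positive
with locally integrable reciprocal. Both are derived from a double obstacle
problem for the Laplacian.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The quadratic Hessian equation:
\begin{equation}\label{eq}
\sigma_2(\nabla^2u)=\tfrac12\big((\Delta u)^2-|\nabla^2u|^2\big)=f>0
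\qquad\mbox{in }\Omega\subset\R^n
\end{equation}
is the flat model for the problem of prescribing the scalar curvature of a
hypersurface. For $n=2$ it is the Monge-Amp\`ere equation. It has two elliptic
branches, $\Delta u>0$ and $\Delta u<0$. A $\mathcal C^2$ solution stays on one
of them by continuity, whereas for rougher solutions the branch is customarily
made a part of the definition, under the name of admissibility; see the survey
\cite{Yuan}. The interior theory of admissible solutions is now available in
all dimensions. After Heinz \cite{Heinz}, Warren and Yuan \cite{WY}, and Shankar
and Yuan \cite{SY} treated $n=2,3,4$, the general case was settled by Li and Wu
\cite{LW}, and extended to H\"older continuous $f$ by Chen, Zhou and Zhu
\cite{CZZ}. The earlier estimates in terms of Sobolev norms
\cite{Urbas, Mooney} also concern admissible solutions. None of these results
applies to a Sobolev function of which one knows only that it satisfies
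(\ref{eq}) almost everywhere, although this is the form in which the equation
appears when it is a constraint on configurations of finite bending energy.

In the plane, the question whether such a function chooses a branch by itself
was answered by \v{S}ver\'ak \cite{Sve1}. His arguments, combined with the
factorization theorem of Iwaniec and \v{S}ver\'ak \cite{IS}, show that a
$W^{2,2}$ function with $\det\nabla^2u\ge c>0$ is locally convex or locally
concave. A complete proof is given by Lewicka, Mahadevan and Pakzad \cite{LMP},
and the counterpart for isometric immersions is due to Hornung and
Vel\v{c}i\'c \cite{HV}. For the determinant in higher dimensions, Guerra and
Tione \cite{GT} proved \v{S}ver\'ak's conjecture \cite{Sve2} that the index of
a bounded Hessian with $\det\nabla^2u\ge c>0$ is constant. These proofs, as
well as the general planar separation theory of \cite{FS, KS}, use the
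topology of a map whose Jacobian has a sign. When $n\ge3$, the condition
$\sigma_2(\nabla^2u)>0$ gives no sign to the Jacobian of $\nabla u$, and we
know of no local result on the choice of branch in (\ref{eq}), even for
$u\in W^{2,\infty}$. The closest statement is the quasiconvexity theorem of
Faraco and Zhong \cite{FZ}, which concerns compactly supported perturbations of
quadratic functions.

Here we solve this problem in every dimension and find the exact Sobolev
threshold. Every $W^{2,2}$ solution of (\ref{eq}) lies on one branch and is
classical, while for each $p<2$ there are $W^{2,p}$ solutions of
$\sigma_2(\nabla^2u)=1$ which visit both branches. The uniform lower bound on
$f$ can be weakened to $1/f\in L^1_\loc$, and the exponent $1$ is optimal. We
also describe the degenerate case $f\geq 0$. There the branch may change, but
only in such a way that $u$ is the difference of two admissible functions with
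Hessians carried by disjoint sets. To our knowledge the last two statements are
new also in the plane. Our method is specific to $\sigma_2$, and we prove
nothing about $\sigma_k$ with $k\ge3$.

In Section \ref{setup} we formulate the problem for Codazzi tensors, which
include both Hessians and second fundamental forms. Section \ref{results}
contains the main results and Section \ref{remarks} discusses their
assumptions. The splitting and separation theorems are proved in Sections
\ref{split} and \ref{separ}. In Section \ref{regul} we deduce the regularity
and the geometric statements; only there do we use the theory of admissible
solutions. Section \ref{below} is devoted to the counterexample for $p<2$.

\section{Codazzi fields and the two branches}\label{setup}

Let $(M,g)$ be a smooth Riemannian manifold without boundary, of dimension
$n\ge2$. For a symmetric $2$-tensor $A$ we write $|A|$ for its Hilbert-Schmidt
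norm and we set:
$$
\sigma_2(A)=\tfrac12\big((\tr A)^2-|A|^2\big),\qquad T(A)=(\tr A)\,g-A .
$$
The set $\{\sigma_2\ge0\}$ is the union of the closed convex cone
$\Gamma=\{|A|\le\tr A\}$ and of its opposite $-\Gamma$. We shall use the
following immediate facts:
\begin{gather}
\sigma_2(A)\ge0\ \Longrightarrow\ |A|\le|\tr A|,\qquad\quad
\tr A=0\ \Longrightarrow\ 2\sigma_2(A)=-|A|^2,\label{alg1}\\
2\big(\sigma_2(\hat A)-\sigma_2(A)\big)
=\big\langle T(A+\hat A),\,\hat A-A\big\rangle.\label{alg2}
\end{gather}

\begin{definition}
A field of symmetric $2$-tensors $A\in L^2_\loc(M)$ is a \emph{Codazzi field}
if, in the sense of distributions:
$$
(\dn A)_{kij}:=\nabla_kA_{ij}-\nabla_jA_{ik}=0 .
$$
\end{definition}

On a simply connected domain in $\R^n$ the Codazzi fields are exactly the
Hessians of $W^{2,2}_\loc$ functions, by the Poincar\'e lemma applied twice.
The second fundamental form of a $W^{2,2}_\loc$ isometric immersion of $M$ in
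$\R^{n+1}$ is a Codazzi field as well; we recall the reason in Section
\ref{regul}.

Contracting the definition, we see that every Codazzi field satisfies:
\begin{equation}\label{divfree}
\dv T(A)=0 .
\end{equation}
On a curved manifold Hessians are Codazzi up to a term of lower order. Namely,
the Ricci identity gives, for every $\phi\in W^{2,2}_\loc(M)$ and in the sense
of distributions:
\begin{equation}\label{ricci}
\dn(\nabla^2\phi)=R*\nabla\phi,\qquad \dv T(\nabla^2\phi)=-\Ric(\nabla\phi),
\end{equation}
where $R*\nabla\phi$ is a contraction of the curvature tensor with
$\nabla\phi$. Both sides of (\ref{divfree}) and (\ref{ricci}) may be tested
with compactly supported $W^{1,2}$ fields, by density.

We call a function $u\in W^{2,2}_\loc(\Omega)$, $\Omega\subset\R^n$,
\emph{admissible} if $\nabla^2u\in\Gamma$ a.e. Throughout, $\sgn 0=0$, and a
domain is an open connected set.

\section{The main results}\label{results}

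Our first result says that the two parts of a Codazzi field which lie on the
two branches are Codazzi separately.

\begin{theorem}\label{thm-split}
Let $A$ be a Codazzi field on $M$ with $\sigma_2(A)\ge0$ a.e. Then
$\sgn(\tr A)\,A$ is a Codazzi field.
\end{theorem}

The second result gives conditions under which only one part is present.

\begin{theorem}\label{thm-separ}
Let $M$ be connected and let $A$ be a Codazzi field on $M$ with
$\sigma_2(A)>0$ a.e. Assume that at least one of the following holds:
$$
{\rm (a)}\quad \frac{1}{\sigma_2(A)}\in L^1_\loc(M),\qquad\qquad
{\rm (b)}\quad \frac{|A|^2}{\sigma_2(A)}\in L^1_\loc(M).
$$
Then either $\tr A>0$ a.e. in $M$, or $\tr A<0$ a.e. in $M$.
\end{theorem}

We prove these theorems in Sections \ref{split} and \ref{separ}. For Hessians,
Theorem \ref{thm-split} takes the following form.

\begin{corollary}\label{cor-split}
Let $\Omega\subset\R^n$ be a simply connected domain and let
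$u\in W^{2,2}_\loc(\Omega)$ satisfy $\sigma_2(\nabla^2u)\ge0$ a.e. Then
$u=u_+-u_-$, where $u_\pm\in W^{2,2}_\loc(\Omega)$ are admissible and:
$$
\nabla^2u_+=\one_{\{\Delta u>0\}}\nabla^2u,\qquad
\nabla^2u_-=-\one_{\{\Delta u<0\}}\nabla^2u .
$$
If in addition $\sigma_2(\nabla^2u)$ is locally bounded, then $u$ has a
continuous representative.
\end{corollary}

Combining Theorem \ref{thm-separ} with the regularity of admissible solutions
\cite{LW, CZZ}, we obtain:

\begin{theorem}\label{thm-reg}
Let $\Omega\subset\R^n$ be a domain, $n\ge2$, and let
$f\in\mathcal C^{k,\alpha}_\loc(\Omega)$ be positive, where $k\ge0$ and
$0<\alpha<1$. If $u\in W^{2,2}_\loc(\Omega)$ satisfies
$\sigma_2(\nabla^2u)=f$ a.e., then $u$ or $-u$ is admissible, and
$u\in\mathcal C^{k+2,\alpha}_\loc(\Omega)$.
\end{theorem}

Both conclusions fail below the exponent $2$.

\begin{theorem}\label{thm-below}
Let $n\ge2$ and $1\le p<2$. There exists $u\in W^{2,p}\big((0,1)^n\big)$ such
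that $\sigma_2(\nabla^2u)=1$ a.e., and such that $\Delta u>0$ a.e. in one
nonempty open set while $\Delta u<0$ a.e. in another.
\end{theorem}

Our last result extends the convexity statement of \cite{HV} to all
dimensions. The immersion is not assumed to be $\mathcal C^1$ or locally a
graph.

\begin{corollary}\label{cor-imm}
Let $M$ be oriented and let $y\in W^{2,2}_\loc(M,\R^{n+1})$ be an isometric
immersion, with second fundamental form $A$ and mean curvature $H=\tr A$.
\begin{itemize}
\item[(i)] On each connected component of the set $\{\Scal>0\}$, the function
$H$ is a.e. positive or a.e. negative.
\item[(ii)] If $\Scal\ge0$ on $M$, then $\sgn(H)A$ is again a solution of the
Gauss and Codazzi equations of the metric $g$.
\end{itemize}
\end{corollary}

\section{Remarks on Theorems \ref{thm-split} and \ref{thm-separ}}
\label{remarks}

\begin{example}\label{example}
The exponent $1$ in condition (a) cannot be lowered. For $a>3/2$ define on the
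cube $(-\frac12,\frac12)^n$:
$$
u(x)=\sgn(x_1)\,|x_1|^a\,e^{x_2^2/2}.
$$
For $a=2$ and $n=2$ this is the example of \cite{LMP}. We have $u\in W^{2,2}$,
$\sgn\Delta u=\sgn x_1$ and:
$$
\sigma_2(\nabla^2u)=a\,|x_1|^{2a-2}\,e^{x_2^2}\,(a-1-x_2^2)>0
\qquad\mbox{for }x_1\neq0 .
$$
Given $q<1$, we get $1/\sigma_2(\nabla^2u)\in L^q$ by taking $a$ close to
$3/2$. The splitting in Corollary \ref{cor-split} is here
$u_\pm=|u|\one_{\{\pm x_1>0\}}$. The quotient in (b) is comparable to
$x_1^{-2}$, so (b) cannot be replaced by $L^q$ integrability with $q<1/2$. We
do not know what happens for $1/2\le q<1$.
\end{example}

\begin{remark}
For $n=2$ and $A=\nabla^2u$, condition (b) says that $\nabla u$ has integrable
dilatation. In that case Theorem \ref{thm-separ} recovers the result of
\cite{Sve1, IS, LMP}, without factorization or degree theory. Condition (a)
gives only $|A|^2/\sigma_2(A)\in L^{1/2}_\loc$, which is below the range of
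\cite{IS}.

Theorem \ref{thm-split} has smooth antecedents. Sacksteder \cite{Sack} for
nonnegative sectional curvature, and Huang and Wu \cite{HW} for nonnegative
scalar curvature, study the totally geodesic points of a hypersurface, where
the branch may change, and show that connected sets of such points lie in
hyperplanes. Their arguments use continuity of the curvature and Sard's
theorem. In our setting the sets $\{\pm\tr A>0\}$ are merely measurable.
\end{remark}

\begin{remark}
Let us describe the mechanism for $A=\nabla^2u$. We replace $u$ by the function
$w$ of least Dirichlet energy between $u-\eta$ and $u+\eta$. It equals $u+\eta$
only where $\Delta u\ge0$, it equals $u-\eta$ only where $\Delta u\le0$, and it
is harmonic on the remaining set $N$. Thus $(w-u)/\eta$ is a Sobolev
approximation of $\sgn\Delta u$, whose transitions take place in $N$. On $N$
the functions $\sigma_2(\nabla^2u)$ and $\sigma_2(\nabla^2w)$ have opposite
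signs, and elsewhere they agree. Since $\sigma_2$ is a null Lagrangian, both
have integrals of order at most $\eta$ over $N$. The bound for $w$ yields the
splitting and the bound for $u$ yields the separation. Comparing a function
with an auxiliary one through a null Lagrangian is a familiar device in the
study of quasiconvexity, cf. \cite{Sve2, FZ}. Here the two obstacles make the
comparison local.

We need the second implication in (\ref{alg1}), which has no analogue for
$\sigma_k$ with $k\ge3$. In fact the splitting fails for $\sigma_3$. If $u$ is
as in Example \ref{example} with $n=3$ and $a=2$, then $v=u+x_3^2$ has
$\det\nabla^2v>0$ a.e., but $\one_{\{\nabla^2v>0\}}\nabla^2v$ is not a Hessian.
\end{remark}

\section{The double obstacle problem and the splitting:
a proof of Theorem \ref{thm-split}}\label{split}

The assertion is local, so we fix a smooth coordinate ball $B$ with compact
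closure in $M$. All integrals are over $B$ unless indicated otherwise, and are
taken with respect to the Riemannian volume. By $C$ we denote constants
independent of the parameter $\eta\in(0,1)$ below.

The first lemma is the classical $W^{2,2}$ regularity for the problem with two
constant obstacles, see \cite{BS}, supplemented by the asymptotics in $\eta$.
We include the proof.

\begin{lemma}\label{lem-obst}
Let $H\in L^2(B)$. For each $\eta>0$ there exists
$\phi=\phi_\eta\in W^{2,2}(B)\cap W^{1,2}_0(B)$ with $|\phi|\le\eta$, such that
the set $N=N_\eta=\{|\phi|<\eta\}$ satisfies:
\begin{gather}
-\Delta\phi=H\one_N\quad\mbox{a.e. in }B,\label{ob1}\\
\nabla\phi=0,\quad\nabla^2\phi=0,\quad\phi H=\eta|H|
\quad\mbox{a.e. in }B\setminus N.\label{ob2}
\end{gather}
Moreover:
\begin{equation}\label{ob3}
\int|\nabla\phi|^2\le\eta\int_N|H|,\qquad
\lim_{\eta\to0}\int_NH^2=0,\qquad
\lim_{\eta\to0}\|\phi\|_{W^{2,2}(B)}=0 .
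\end{equation}
\end{lemma}

\begin{proof}
{\bf 1.} For $\delta>0$, let $\phi^\delta$ minimize over $W^{1,2}_0(B)$ the
convex functional:
$$
\int\tfrac12|\nabla\phi|^2+\tfrac1{2\delta}\dist^2\big(\phi,[-\eta,\eta]\big)
-H\phi .
$$
Then $-\Delta\phi^\delta+b^\delta=H$, where $b^\delta=\beta_\delta(\phi^\delta)$
and $\beta_\delta$ is a nondecreasing Lipschitz function that vanishes exactly
on $[-\eta,\eta]$. Testing with $b^\delta\in W^{1,2}_0(B)$ gives
$\|b^\delta\|_{L^2}\le\|H\|_{L^2}$. Hence $\phi^\delta$ is bounded in
$W^{2,2}(B)$. Along a sequence $\delta\to0$ we have $\phi^\delta\to\phi$ weakly
in $W^{2,2}$ and a.e., and $b^\delta\rightharpoonup b$ in $L^2$, so that
$-\Delta\phi+b=H$. Since
$\dist(\phi^\delta,[-\eta,\eta])=\delta|b^\delta|$, we get $|\phi|\le\eta$.

On the set $\{\phi>-\eta\}$ the negative parts of $b^\delta$ tend to $0$ a.e.
Being bounded in $L^2$, they tend to $0$ weakly, so $b\ge0$ a.e. on this set.
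Likewise $b\le0$ a.e. on $\{\phi<\eta\}$. In particular $b=0$ a.e. in $N$. The
gradient of a Sobolev function vanishes a.e. on each of its level sets.
Applying this to $\phi$ and then to its first derivatives, we obtain
$\nabla\phi=0$ and $\nabla^2\phi=0$ a.e. in $B\setminus N$. Consequently $b=H$
a.e. in $B\setminus N$, and (\ref{ob1}), (\ref{ob2}) follow.

\smallskip

{\bf 2.} The inequality in (\ref{ob3}) is obtained by testing (\ref{ob1}) with
$\phi$. The functions $H\one_{N_\eta}=-\Delta\phi_\eta$ are bounded in $L^2$,
and they tend to $0$ as distributions because $|\phi_\eta|\le\eta$. Therefore
they tend to $0$ weakly in $L^2$. Pairing them with $H$ gives
$\int_NH^2\to0$. The last assertion follows from
$\|\phi\|_{W^{2,2}}\le C\|H\one_N\|_{L^2}$.
\end{proof}

The second lemma expresses the null Lagrangian property of $\sigma_2$.

\begin{lemma}\label{lem-null}
Let $A$ be a Codazzi field, let $\phi\in W^{2,2}(B)$ and put
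$\hat A=A+\nabla^2\phi$. Then for every $\chi\in\mathcal C_c^\infty(B)$:
$$
2\int\chi\big(\sigma_2(\hat A)-\sigma_2(A)\big)
=\int\phi\,\big\langle T(A+\hat A),\nabla^2\chi\big\rangle
+\int\Ric\big(\nabla\phi,\chi\nabla\phi-\phi\nabla\chi\big).
$$
\end{lemma}

\begin{proof}
By (\ref{divfree}) and (\ref{ricci}), the symmetric field
$S=T(A+\hat A)\in L^2(B)$ has $\dv S=-\Ric(\nabla\phi)$. We test this identity
with the compactly supported $W^{1,2}$ vector field
$V=\chi\nabla\phi-\phi\nabla\chi$. The symmetric part of $\nabla V$ is
$\chi\nabla^2\phi-\phi\nabla^2\chi$, whence:
$$
\int\chi\,\langle S,\nabla^2\phi\rangle-\int\phi\,\langle S,\nabla^2\chi\rangle
=\int\Ric(\nabla\phi,V).
$$
It remains to use (\ref{alg2}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-split}.}

{\bf 1.} Apply Lemma \ref{lem-obst} to $H=\tr A$ and denote:
$$
\sigma=\sigma_2(A),\qquad s=\sgn H,\qquad\psi=\frac{\phi}{\eta},\qquad
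\hat A=A+\nabla^2\phi .
$$
By (\ref{ob1}) we have $\tr\hat A=0$ a.e. in $N$, so that
$2\sigma_2(\hat A)=-|\hat A|^2$ there. By (\ref{ob2}), a.e. in $B\setminus N$
we have $\hat A=A$, and also $\psi=s$ unless $H=0$. Since $|A|\le|H|$ by
(\ref{alg1}), it follows that:
\begin{equation}\label{offN}
\psi\hat A=\psi A=sA\qquad\mbox{a.e. in }B\setminus N .
\end{equation}
Lemma \ref{lem-null} now reads, for every $\chi\in\mathcal C_c^\infty(B)$:
\begin{equation}\label{key}
\int_N\chi\big(2\sigma+|\hat A|^2\big)
=-\int\phi\,\big\langle T(A+\hat A),\nabla^2\chi\big\rangle
-\int\Ric\big(\nabla\phi,\chi\nabla\phi-\phi\nabla\chi\big).
\end{equation}
In view of $|\phi|\le\eta$ and (\ref{ob3}), the right hand side is bounded by
$C\eta$. Taking $\chi\ge0$ and recalling that $\sigma\ge0$, we conclude that
for every compact set $K\subset B$:
\begin{equation}\label{small}
\int_{N\cap K}|\hat A|^2\le C_K\,\eta .
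\end{equation}

\smallskip

{\bf 2.} By (\ref{offN}) and (\ref{alg1}):
$$
|\psi\hat A-sA|\le\big(|\nabla^2\phi|+2|H|\big)\one_N\qquad\mbox{a.e. in }B,
$$
so (\ref{ob3}) implies that $\psi\hat A\to sA$ in $L^2(B)$ as $\eta\to0$.

We have $\psi\in W^{1,2}\cap L^\infty$, while $\hat A$ and
$\dn\hat A=R*\nabla\phi$ belong to $L^2$. The product of $\psi$ with a smooth
test field is thus a legitimate test field, and the product rule holds in the
sense of distributions:
$$
\big(\dn(\psi\hat A)\big)_{kij}
=\nabla_k\psi\,\hat A_{ij}-\nabla_j\psi\,\hat A_{ik}
+\psi\,(R*\nabla\phi)_{kij}.
$$
The last term tends to $0$ in $L^2(B)$. The gradient of $\psi$ vanishes a.e.
outside $N$, and $\int|\nabla\psi|^2\le\eta^{-1}\int_N|H|$ by (\ref{ob3}).
Together with (\ref{small}) this gives:
$$
\int_K|\nabla\psi|\,|\hat A|
\le\Big(\frac1\eta\int_N|H|\Big)^{1/2}\big(C_K\,\eta\big)^{1/2}
=\Big(C_K\int_N|H|\Big)^{1/2}\longrightarrow0 .
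$$
Hence $\dn(\psi\hat A)\to0$ in $L^1_\loc(B)$. Passing to the limit we obtain
$\dn(sA)=0$ in $B$, as claimed.\qed

\section{Separation of the branches: a proof of Theorem \ref{thm-separ}}
\label{separ}

We keep the notation of the previous section. Since $M$ is connected, it is
enough to show that $s$ is locally constant in $B$. Fix
$\zeta\in\mathcal C_c^\infty(B)$ with $0\le\zeta\le1$, and define:
$$
m=m(\eta)=\int_N\zeta^4,\qquad e=e(\eta)=\int_N\zeta^6|H| .
$$
The symbol $o(1)$ refers to the limit $\eta\to0$.

\medskip

{\bf 1.} As $\sigma>0$, we have $H\ne0$ a.e. For each $t>0$:
$$
|N|\le\big|B\cap\{|H|<t\}\big|+t^{-2}\int_NH^2,
$$
so (\ref{ob3}) implies $|N|\to0$. In particular $m\to0$, and the integral over
$N$ of any fixed $L^1(B)$ function is $o(1)$. Also $\psi\to s$ in $L^1(B)$,
because $\psi=s$ a.e. outside $N$.

Test (\ref{ob1}) with $\zeta^6\phi$. Since $\nabla\phi$ vanishes a.e. outside
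$N$, Young's inequality gives:
$$
\int\zeta^6|\nabla\phi|^2\le\eta e+C\eta\int_N\zeta^5|\nabla\phi|
\le\eta e+\frac12\int\zeta^6|\nabla\phi|^2+C\eta^2m,
$$
and hence:
\begin{equation}\label{cacc}
\int\zeta^6|\nabla\phi|^2\le C(\eta e+\eta^2m).
\end{equation}
By the Cauchy-Schwarz inequality:
$$
\Big(\int\zeta^5|\nabla\psi|\Big)^2\le m\int\zeta^6|\nabla\psi|^2
\le C\Big(\frac{me}{\eta}+m^2\Big).
$$
Suppose we know that:
\begin{equation}\label{goal}
me=o(\eta).
\end{equation}
Then $\nabla\psi\to0$ in $L^1_\loc(\{\zeta>0\})$, and so $\nabla s=0$ in
$\{\zeta>0\}$. As $\zeta$ is arbitrary, the theorem follows. It remains to
prove (\ref{goal}).

\medskip

{\bf 2.} We first use the splitting to confine the right hand side of
(\ref{key}) to $N$. Take $\chi=\zeta^8$, so that $|\nabla\chi|\le C\zeta^7$ and
$|\nabla^2\chi|\le C\zeta^6$. By Theorem \ref{thm-split} the field $sA$ is
Codazzi, and (\ref{divfree}) yields
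$\int\langle T(sA),\nabla^2\chi\rangle=0$. Therefore:
$$
\int\phi\,\big\langle T(A+\hat A),\nabla^2\chi\big\rangle
=\eta\int\big\langle T(\psi A+\psi\hat A-2sA),\nabla^2\chi\big\rangle .
$$
By (\ref{offN}), the last integrand vanishes a.e. outside $N$. Using
$|A|\le|H|$, we bound the absolute value of this expression by:
$$
C\eta\int_N\zeta^6\big(|H|+|\hat A|\big)
\le C\eta e+\int_N\zeta^8|\hat A|^2+C\eta^2m .
$$
By (\ref{cacc}), the curvature term in (\ref{key}) is bounded in absolute value
by:
$$
C\int\zeta^8|\nabla\phi|^2+C\eta\int_N\zeta^7|\nabla\phi|
\le C\int\zeta^6|\nabla\phi|^2+C\eta^2m\le C(\eta e+\eta^2m).
$$
The integrals of $\zeta^8|\hat A|^2$ on the two sides of (\ref{key}) cancel,
and we arrive at:
\begin{equation}\label{flux}
\int_N\zeta^8\sigma\le C(\eta e+\eta^2m).
\end{equation}

\medskip

{\bf 3.} Assume (a). By the Cauchy-Schwarz inequality and (\ref{ob3}):
$$
e\le m^{1/2}\Big(\int_NH^2\Big)^{1/2}=o(1)\,m^{1/2}.
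$$
Using the Cauchy-Schwarz inequality again, and then (\ref{flux}):
$$
m^2\le\int_N\zeta^8\sigma\,\int_N\frac1\sigma
\le o(1)\,(\eta e+\eta^2m)\le o(1)\,\eta\,m^{1/2}.
$$
Thus $m^{3/2}=o(\eta)$, and $me\le o(1)\,m^{3/2}=o(\eta)$, which is
(\ref{goal}).

Assume (b). Then $H^2/\sigma=|A|^2/\sigma+2\in L^1(B)$, and (\ref{flux}) gives:
$$
e^2\le\int_N\zeta^8\sigma\,\int_N\frac{H^2}{\sigma}\le o(1)\,(\eta e+\eta^2).
$$
Hence $e=o(\eta)$, and (\ref{goal}) holds in this case too. The proof of
Theorem \ref{thm-separ} is complete.\qed

\section{Regularity and isometric immersions: proofs of Theorem \ref{thm-reg}
and Corollaries \ref{cor-split}, \ref{cor-imm}}\label{regul}

We quote two results on admissible functions. Following \cite{TW}, a
subharmonic function $v$ on $\Omega\subset\R^n$ is called \emph{$2$-convex} if
its mollifications have Hessians in $\Gamma$.

\begin{theorem}[Trudinger and Wang \cite{TW}, Labutin \cite{Lab}]\label{thm-TW}
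To each $2$-convex function $v$ there corresponds a Radon measure $\mu_2[v]$.
It equals $\sigma_2(\nabla^2v)\,{\rm d}x$ for smooth $v$, and it depends weakly
continuously on $v$ with respect to $L^1_\loc$ convergence. If $\mu_2[v]$ has a
locally bounded density, then $v$ is continuous.
\end{theorem}

The last sentence deserves a comment. For $n\le3$ all $2$-convex functions are
continuous \cite{TW}. For $n\ge4$ and bounded density, the upper Wolff
potential estimate of \cite{Lab} states that:
$$
-v(x)\le Cr^2+C\inf_{B(x,r)}(-v)\qquad\mbox{whenever }v\le0\mbox{ in }B(x,4r).
$$
In particular $v$ is everywhere finite. Given $x_0$, we apply the estimate to
$v-M_r$, where $M_r=\sup_{B(x_0,5r)}v$, and obtain
$0\le M_r-v(x)\le Cr^2+C(M_r-v(x_0))$ for $|x-x_0|<r$. By upper semicontinuity
$M_r\to v(x_0)$ as $r\to0$, so $v$ is continuous at $x_0$.

\begin{theorem}[Chen, Zhou and Zhu \cite{CZZ}; in this form
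{\cite[Theorem 4.1]{Lyu}}]\label{thm-CZZ}
Let $n\ge2$ and $0<\alpha<1$. Let $v$ be continuous and $2$-convex in $\Omega$,
with $\mu_2[v]=f\,{\rm d}x$, where $f\in\mathcal C^{0,\alpha}_\loc(\Omega)$ is
bounded between two positive constants. Then
$v\in\mathcal C^{2,\alpha}_\loc(\Omega)$.
\end{theorem}

Let now $v\in W^{2,2}_\loc(\Omega)$ be admissible. Since $\Gamma$ is closed and
convex, the mollifications $v_\epsilon$ have Hessians in $\Gamma$, so the
subharmonic representative of $v$ is $2$-convex. As
$\sigma_2(\nabla^2v_\epsilon)\to\sigma_2(\nabla^2v)$ in $L^1_\loc$, Theorem
\ref{thm-TW} gives:
\begin{equation}\label{meas}
\mu_2[v]=\sigma_2(\nabla^2v)\,{\rm d}x .
\end{equation}

\medskip

\noindent{\bf Proof of Corollary \ref{cor-split}.}
By Theorem \ref{thm-split} there is $\tilde u\in W^{2,2}_\loc(\Omega)$ with
$\nabla^2\tilde u=\sgn(\Delta u)\nabla^2u$. Set
$u_\pm=\frac12(\tilde u\pm u)$. Since $\nabla^2u=0$ a.e. on $\{\Delta u=0\}$,
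these functions have the stated Hessians, and so they are admissible. Further,
$0\le\sigma_2(\nabla^2u_\pm)\le\sigma_2(\nabla^2u)$. If the latter function is
locally bounded, then $u_\pm$ are continuous by (\ref{meas}) and Theorem
\ref{thm-TW}.\qed

\medskip

\noindent{\bf Proof of Theorem \ref{thm-reg}.}
Condition (a) of Theorem \ref{thm-separ} holds for $A=\nabla^2u$. After
possibly replacing $u$ by $-u$, we may thus assume that $u$ is admissible. By
(\ref{meas}) and Theorem \ref{thm-TW}, $u$ is continuous and
$\mu_2[u]=f\,{\rm d}x$. Theorem \ref{thm-CZZ}, applied on small balls, gives
$u\in\mathcal C^{2,\alpha}_\loc$. The linearization of (\ref{eq}) has the
coefficient matrix $T(\nabla^2u)$, which is H\"older continuous, and positive
definite because $|\nabla^2u|<\Delta u$. Higher regularity follows from the
Schauder estimates.\qed

\medskip

\noindent{\bf Proof of Corollary \ref{cor-imm}.}
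In positively oriented local coordinates, the vectors $\partial_iy$ and the
unit normal $\nu$ belong to $W^{1,2}_\loc\cap L^\infty_\loc$. Differentiating
their scalar products we obtain, almost everywhere:
$$
\partial_{ij}y=\Gamma_{ij}^l\,\partial_ly+A_{ij}\,\nu,\qquad
\partial_k\nu=-A_k^l\,\partial_ly,
$$
where $\Gamma_{ij}^l$ are the Christoffel symbols of $g$. For all
$V,W\in W^{1,2}_\loc$ there holds, by smooth approximation and in the sense of
distributions:
$$
\partial_k\langle V,\partial_jW\rangle-\partial_j\langle V,\partial_kW\rangle
=\langle\partial_kV,\partial_jW\rangle-\langle\partial_jV,\partial_kW\rangle .
$$
The choice $(V,W)=(\nu,\partial_iy)$ gives $\dn A=0$. The choice
$(V,W)=(\partial_ly,\partial_iy)$ gives the Gauss equation a.e., and its trace
is $2\sigma_2(A)=\Scal$. Assertion (i) now follows from Theorem
\ref{thm-separ}(a). In (ii), the Codazzi equation for $\sgn(H)A$ follows from
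Theorem \ref{thm-split}. The Gauss equation is quadratic in $A$, and
$\sgn(H)A=\pm A$ at almost every point, so it is preserved as well.\qed

\section{Solutions below the energy space: a proof of Theorem \ref{thm-below}}
\label{below}

For a function of the first two variables, $\sigma_2(\nabla^2u)$ is the
determinant of its $2\times2$ Hessian. It is thus enough to consider $n=2$. We
combine radial solutions having a conical point with a staircase of laminates,
a technique introduced by Faraco \cite{Far} and applied to Hessians in
\cite{CFM, LM}. In this section $\|\cdot\|$ is the operator norm of a matrix,
and $p\in[1,2)$ is fixed.

\begin{lemma}\label{lem-cone}
Let $q$ be a quadratic polynomial whose Hessian $Q$ is definite, with
$\det Q\ge1$. Let $E=\{|\langle Q(x-x_0),x-x_0\rangle|<\rho\}$ be an ellipse.
Then there is $v\in q+W^{2,p}_0(E)$ such that a.e. in $E$ we have
$\det\nabla^2v=1$ and $\nabla^2v$ is definite of the same sign as $Q$.
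Moreover:
$$
\int_E\|\nabla^2v\|^p\le C_p\,\|Q\|^p\,|E| .
$$
\end{lemma}

\begin{proof}
Assume first that $q=\lambda|x|^2/2$ with $\lambda\ge1$, and that $E$ is the
unit disk. Let $v$ be the radial function with $v(1)=\lambda/2$ and
$v'(r)=\sqrt{r^2+\lambda^2-1}$. It agrees with $q$ to first order on
$\partial E$. The eigenvalues $v''$ and $v'/r$ of its Hessian are positive,
have product $1$, and are at most $\lambda/r$. Since $\nabla v$ is bounded and
$p<2$, the claim follows.

The general case reduces to this one by changing the sign, subtracting an
affine function, translating, dilating, and applying a linear change of
variables $P$ with $\det P=1$ and $P^TQP=\lambda\,{\rm Id}$. Undoing the last
step multiplies norms of Hessians by at most $\|P^{-1}\|^2=\|Q\|/\lambda$.
\end{proof}

\begin{lemma}\label{lem-step}
Let $\Lambda\ge2$ and $a\ge1$. Let $U\subset\R^2$ be nonempty, open and
bounded, and let $v\in\mathcal C^\infty(U)$ satisfy $\|\nabla^2v\|\le a$. Then
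there are a finite union $F\subset U$ of disjoint closed ellipses and a
function $\tilde v$, with $\tilde v-v\in W^{2,p}$ compactly supported in $U$,
such that:
\begin{itemize}
\item[(i)] $\det\nabla^2\tilde v=1$ a.e. in $F$, and $\nabla^2\tilde v$ is a.e.
positive definite in one of the ellipses and a.e. negative definite in another;
\item[(ii)] in $U\setminus F$ the function $\tilde v$ is smooth and
$\|\nabla^2\tilde v\|\le3\Lambda a$; moreover
$|U\setminus F|\le9\Lambda^{-2}|U|$;
\item[(iii)] $\int_U\|\nabla^2\tilde v\|^p\le C_p(\Lambda a)^p|U|$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf 1.} Choose finitely many small disjoint closed disks which cover almost
all of $U$. In each of them replace $v$ by its second order Taylor polynomial
at the center, using a cutoff near the boundary of the disk. For sufficiently
small disks this changes $v$ arbitrarily little in $\mathcal C^2$. We obtain a
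smooth function whose Hessian is constant, of norm at most $a$, on each of
finitely many open disks covering $U$ up to an arbitrarily small measure.

\smallskip

{\bf 2.} We recall the basic lamination step. Suppose that $\nabla^2v=Q$ in an
open set $V$, and let $\xi$ be a unit vector and $t_-<0<t_+$. Let
$\theta_\pm>0$ satisfy $\theta_++\theta_-=1$ and $\theta_+t_++\theta_-t_-=0$.
Choose a smooth $1$-periodic function $S$ such that $S''\in[t_-,t_+]$, and
$S''=t_\pm$ on open subsets of the period with measures close to $\theta_\pm$.
Choose $\chi\in\mathcal C_c^\infty(V,[0,1])$ equal to $1$ on an open set of
nearly full measure, and add to $v$ the function:
$$
\delta^2\chi(x)\,S\big(\langle x,\xi\rangle/\delta\big).
$$
For small $\delta$, the new Hessian is everywhere in $V$ arbitrarily close to
the segment $Q+[t_-,t_+]\,\xi\otimes\xi$. It is exactly
$Q+t_\pm\,\xi\otimes\xi$ on open sets of measures arbitrarily close to
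$\theta_\pm|V|$.

\smallskip

{\bf 3.} Put $b=2a$ and $L=\Lambda b$. In each disk of step 1 we work in an
eigenbasis of the Hessian and write it as $(q_1,q_2)$, where $|q_i|\le a$. We
apply step 2 four times, each time splitting one eigenvalue:
\begin{align*}
(q_1,q_2)&\ \longrightarrow\ (-b,q_2)\ \mbox{ or }\ (L,q_2),&
(L,q_2)&\ \longrightarrow\ (L,b)\ \mbox{ or }\ (L,-L),\\
(-b,q_2)&\ \longrightarrow\ (-b,-b)\ \mbox{ or }\ (-b,L),&
(-b,L)&\ \longrightarrow\ (b,L)\ \mbox{ or }\ (-L,L).
\end{align*}
In each splitting both weights are positive, and the weight of the second
outcome is at most $2b/(L+b)<2/\Lambda$. The indefinite final values $(L,-L)$
and $(-L,L)$ therefore have total weight less than $8\Lambda^{-2}$. The other
final values $(L,b)$, $(-b,-b)$ and $(b,L)$ are definite, with determinants at
least $1$. All matrices involved have norm at most $L=2\Lambda a$, so the
resulting smooth function has Hessian of norm at most $3\Lambda a$ in $U$.

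By Vitali's theorem, we cover the open sets where the Hessian takes a definite
final value by finitely many disjoint closed ellipses of the corresponding
shapes, up to an arbitrarily small measure. In each ellipse we apply Lemma
\ref{lem-cone}. Choosing all the losses of measure small enough, we obtain (i),
(ii) and (iii).
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-below}.}
Since $p<2$, we can fix $\Lambda\ge2$ with
$9\Lambda^{-2}(3\Lambda)^p\le\frac12$. Start from $u_0=0$ in $U_0=(0,1)^2$.
Given $u_k$ and $U_k$, apply Lemma \ref{lem-step} in $U_k$ with
$a_k=(3\Lambda)^k$. Call the modified function $u_{k+1}$, and let $U_{k+1}$ be
$U_k$ with the new ellipses removed. Then $|U_k|\le(9\Lambda^{-2})^k$ and:
$$
\int_{U_0}\|\nabla^2(u_{k+1}-u_k)\|^p\le C_p\,\Lambda^p\,a_k^p\,|U_k|
\le C_p\,\Lambda^p\,2^{-k}.
$$
Hence $u_k$ converges in $W^{2,p}_0(U_0)$ to some $u$. We have $u=u_k$ outside
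$U_k$, and $|U_k|\to0$, so $\det\nabla^2u=1$ a.e. By Lemma \ref{lem-step}(i),
$\Delta u$ is a.e. positive in one of the ellipses of the first generation and
a.e. negative in another. This proves Theorem \ref{thm-below}.\qed

\end{document}
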